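\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kb}{\overline{\mathbb{K}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\theenumi}{\roman{enumi}}

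\begin{document}

\title[A Lehmer bound for all Drinfeld modules]
{An almost quadratic Lehmer bound \\ for all Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that on every Drinfeld module of generic characteristic over a global function field, a non-torsion point of degree $d$ has canonical height at least $c\,d^{-2-\eps}$, whatever the rank, the endomorphisms or the reduction of the module. For $n$ independent points the exponent improves to $1+1/n+\eps$. The proof bounds the genus of the field of definition from both sides, using graded Pad\'e approximation to the generating series of an orbit.
\end{abstract}

\maketitle

\section{Introduction}
This paper gives a lower bound for the canonical height on an arbitrary Drinfeld module, with an exponent that is independent of the rank. Denis~\cite{Denis} constructed this height and proposed an analogue of Lehmer's conjecture for it. For separable points of the Carlitz module he proved the conjecture up to logarithmic factors, following Dobrowolski~\cite{Dobrowolski}. Demangos~\cite{Demangos} and Bosser and Galateau~\cite{BG} obtained bounds of the same kind under hypotheses of complex multiplication or supersingular reduction. David and Pacheco~\cite{DP} treated points in abelian extensions, and Ghioca~\cite{Ghioca} proved lower bounds for local heights, while showing that the local form of the conjecture is false. For arbitrary points of an arbitrary module, Bosser and Galateau~\cite{BG} found a bound that is polynomial in the degree. As far as we know, in all earlier bounds of this generality the exponent grows with the rank. For comparison, Masser's bound~\cite{Masser} for an arbitrary elliptic curve over a number field has exponent $3+\eps$, and the recent bounds of Mello~\cite{Mello1}, \cite{Mello2} with exponent $1+\eps$, for polynomials and for elliptic curves, require a prime of Frobenius type or of supersingular reduction. Here we obtain the exponent $2+\eps$ in every rank, and we use no lift of Frobenius.

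Write $\A=\F_q[T]$ and $\K=\F_q(T)$, let $p$ be the characteristic, and fix an algebraic closure $\Kb$ of $\K$. With $\tau(x)=x^q$, a \emph{Drinfeld module} $\phi$ of rank $r\geq 1$ over $\Kb$ is the $\F_q$-algebra homomorphism $\A\to\Kb\{\tau\}$ determined by
\begin{equation}\label{phi}
\phi_T=T+A_1\tau+\dots+A_r\tau^r,\qquad A_i\in\Kb,\quad A_r\neq 0.
\end{equation}
We put $K=\K(A_1,\dots,A_r)$, and $\End(\phi)$ denotes the centralizer of $\phi_T$ in $\Kb\{\tau\}$ (see \cite[Ch.~4]{Goss} for background). Points of $\Kb$ will be called \emph{independent} if they are linearly independent over $\End(\phi)$. The kernel of a nonzero endomorphism is a finite $\A$-module, so a single point is independent exactly when it is not torsion.

Let $L\subset\Kb$ be a finite extension of $\K$. For a place $v$ of $L$ with residue field $\F_v$, set
\[
w_v:=\frac{[\F_v:\F_q]}{[L:\K]},\qquad \ell_v(x):=-w_v\ord_v(x),\qquad \ell_v^+(x):=\max(\ell_v(x),0).
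\]
Then
\begin{equation}\label{product}
\sum_v\ell_v(x)=0\quad(x\in L^\times),\qquad \sum_v\ell_v^+(T)=1.
\end{equation}
The Weil height $h(x):=\sum_v\ell_v^+(x)$ does not depend on $L$, and the \emph{canonical height} is
\[
\hh(\alpha):=\lim_{i\to\infty}q^{-ri}\,h(\phi_{T^i}(\alpha)).
\]
Denis's conjecture asserts that $\hh(\alpha)\geq c(\phi)/d$, with $c(\phi)>0$, for each non-torsion point $\alpha$ of degree $d$ over $K$. We prove that, for every $\eps>0$,
\begin{equation}\label{main1}
\hh(\alpha)\geq \frac{c(\phi,\eps)}{d^{\,2+\eps}}.
\end{equation}
More generally, if $\alpha_1,\dots,\alpha_n$ are independent and generate an extension of degree $d$, then
\begin{equation}\label{mainn}
\max_k\,\hh(\alpha_k)\geq\frac{c(\phi,n,\eps)}{d^{\,1+1/n+\eps}}.
\end{equation}
We do not reach the conjectured exponent $1$. By \eqref{mainn}, however, in any field of degree $d$ the exponent $1+\eps$ can fail for at most $1/\eps$ independent points.

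The link between height and degree is the normalized genus
\begin{equation}\label{gamma}
\gamma(L):=\sum_v w_v\ord_v(\omega)=\frac{(2g_L-2)[\F_L:\F_q]}{[L:\K]},
\end{equation}
where $\omega$ is a nonzero differential, $g_L$ is the genus and $\F_L$ is the constant field of $L$. Suppose that $\hh(\alpha)$ is about $q^{-rM}$ and is at most $1/d$. Up to small errors, we show that the field $L$ generated by $\alpha$ satisfies
\begin{equation}\label{squeeze}
\frac{M}{2}\ \leq\ \gamma(L)\ \leq\ \frac{\log_q d}{r}.
\end{equation}
The first inequality is the main point. It comes from the series $\sum_i\phi_{T^i}(\alpha)t^{-i-1}$, whose coefficients are the iterates expanded by El-Guindy and Papanikolas in \cite[\S 8]{EP1}. Up to sign, this series satisfies the difference equation of the Anderson generating functions, from which logarithms and periods are computed (see \cite{Anderson}, \cite{EP2}). Differentiating the orbit of $\alpha$ shows that $d\alpha/dT$ is very close, at all infinite places at once, to a linear combination of truncations of this series and its twists at $t=T$. We prove that such a combination cannot be approximated much better than Dirichlet's exponent $2$ allows. So $d\alpha/dT$ has many poles, and $L$ is highly ramified.

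In \S 2 we recall what we need about local heights, and in \S 3 we prove the second inequality of \eqref{squeeze} (Theorem~\ref{upper}). In \S 4 we introduce the generating series and its difference equation. In \S 5 we prove a zero estimate for graded Pad\'e approximants that is uniform in the points (Theorem~\ref{pade}). Graded approximants were devised by Chudnovsky~\cite{Chudnovsky} for values of $E$-functions, and the zero estimates needed in that setting were proved by Zudilin~\cite{Zudilin} and by Fischler and Rivoal~\cite{FR}. We borrow their construction, with Frobenius in place of the differential equation. In \S 6 we deduce the first inequality of \eqref{squeeze} (Theorem~\ref{lower}). In \S 7 we combine the two and obtain \eqref{mainn} and \eqref{main1} (Theorem~\ref{main} and Corollary~\ref{lehmer}).

\textbf{Conventions.} In \S\S 2--6 we assume that $A_r=1$. This can be arranged by an isomorphism over $\Kb$, as explained in \S 7. The field $L$ is always a finite extension of $K$ in $\Kb$, and $\ell_v$ is extended to an algebraic closure $\overline{L}_v$ of the completion.

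\section{Local heights}
For a place $v$ of $L$ put
\[
c_v:=\max\bigl(\ell_v^+(T),\ell_v^+(A_1),\dots,\ell_v^+(A_r)\bigr),\qquad h_\phi:=\sum_vc_v.
\]
The number $h_\phi$ does not depend on $L$. The following facts are standard (see \cite{Poonen}).

\begin{lemma}\label{heights}
\begin{enumerate}
\item For $x\in\overline{L}_v$ the limit $\hh_v(x):=\lim_i q^{-ri}\ell_v^+(\phi_{T^i}(x))$ exists, and
\[
\hh_v(x)\geq0,\qquad \hh_v(\phi_T(x))=q^r\,\hh_v(x),\qquad |\hh_v(x)-\ell_v^+(x)|\leq c_v.
\]
\item If $\alpha\in\Kb$ has separable degree $s$ over $L$, then $s\,\hh(\alpha)=\sum_v\sum_\iota\hh_v(\iota\alpha)$, where $\iota$ runs over the $L$-embeddings of $L(\alpha)$ in $\overline{L}_v$.
\item If $\alpha\in L$ and $q^{rM}\hh(\alpha)\leq1$, then
\[
\sum_v\ \max_{0\leq i\leq M}\ell_v^+(\phi_{T^i}(\alpha))\leq 1+h_\phi.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\ell_v(\phi_T(x))\leq q^r\max(\ell_v(x),c_v)$, with equality if $\ell_v(x)>c_v$. Thus the sequence $q^{-ri}\max(\ell_v(\phi_{T^i}(x)),c_v)$ is non-increasing, and it is constant if $\ell_v(x)>c_v$. This gives (i). For (ii), apply the formula $s\,h(x)=\sum_v\sum_\iota\ell_v^+(\iota x)$ to $x=\phi_{T^i}(\alpha)$, divide by $q^{ri}$, and let $i\to\infty$ using (i). In (iii) the term at $v$ is at most $q^{rM}\hh_v(\alpha)+c_v$.
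\end{proof}

\section{An upper bound for the genus}
We estimate the discriminant of $L(\alpha)/L$ by means of monic polynomials that are small wherever $\hh_v$ is small. Bases built from iterates were used for a related purpose by Baker~\cite{Baker}. We need the exact coefficient $1/r$ in \eqref{squeeze}, and to get it we start from Newton interpolation on a group of torsion points, ordered greedily as in \cite{Bhargava}.

\begin{lemma}\label{block}
Let $a\geq1$, $\psi=\phi_{T^a}$ and $b=q^{ra}$, and assume that $L$ contains $\La:=\ker\psi$. Let $v$ be a place of $L$ and put $\kappa_v:=a\,\ell_v^+(T)+c_v$. For $0\leq j<b$ there are monic polynomials $B_j\in L[x]$ of degree $j$ and real numbers $\rho_j\leq bc_v$ such that
\[
\sum_{j<b}\rho_j\leq\frac{b\kappa_v}{2},\qquad \ell_v(B_j(x))\leq\rho_j+\ell_v^+(\psi(x))\quad\text{for all }x\in\overline{L}_v.
\]
If $c_v=0$, then all $\rho_j$ are $0$.
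\end{lemma}

\begin{proof}
For $\kappa\geq0$ put $H(x):=\max(\ell_v(x),-\kappa)$, and consider the logarithmic Gauss norm $\|\sum g_iY^i\|:=\max_i(\ell_v(g_i)-i\kappa)$. If $\kappa=0$ then $\|\psi\|\geq0$, because $\psi$ is monic. On the other hand $\|\phi_T(G)\|\leq\|G\|+\ell_v^+(T)$ whenever $\|G\|\leq-c_v$, so $\|\psi\|\leq0$ if $\kappa=\kappa_v$. By continuity we may fix $\kappa\in[0,\kappa_v]$ with $\|\psi\|=0$. Taking norms in $\prod_{\la\in\La}(Y+x-\la)=\psi(x)+\psi(Y)$ gives
\begin{equation}\label{gauss}
\sum_{\la\in\La}H(x-\la)=\ell_v^+(\psi(x)).
\end{equation}

Order the elements of $\La$ as $\la_0,\dots,\la_{b-1}$ so that each $\la_j$ maximizes $\sum_{i<j}H(\la-\la_i)$ among the $\la$ not yet chosen. Let $\rho_j$ be this maximum and let $B_j:=\prod_{i<j}(x-\la_i)$. Since $\hh_v$ vanishes on $\La$, we have $-\kappa\leq H\leq c_v$ there. Hence $\rho_j\leq bc_v$, and $\rho_j=0$ if $c_v=0$. Summing \eqref{gauss} over $x\in\La$ gives $2\sum_j\rho_j-b\kappa=0$.

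Given $x$ and $j$, let $\la$ be an element of $\{\la_j,\dots,\la_{b-1}\}$ nearest to $x$. The ultrametric inequality gives $H(x-\la_i)\geq H(\la-\la_i)$ for $i\geq j$. Using \eqref{gauss} at $x$ and then at $\la$, we find
\[
\ell_v(B_j(x))\leq\sum_{i<j}H(x-\la_i)\leq\ell_v^+(\psi(x))-\sum_{i\geq j}H(\la-\la_i)
=\ell_v^+(\psi(x))+\sum_{i<j}H(\la-\la_i),
\]
and the last sum is at most $\rho_j$.
\end{proof}

\begin{theorem}\label{upper}
For every $\eps>0$ there are a finite separable extension $K'/K$ and a constant $C=C(\phi,\eps)$ such that, for all $L\supset K'$ and all $\alpha\in\Kb$ of degree $d$ over $L$,
\[
\gamma(L(\alpha))\leq\max(\gamma(L),0)+\Bigl(\frac1r+\eps\Bigr)\log_qd+C\bigl(1+d\,\hh(\alpha)\bigr).
\]
\end{theorem}

\begin{proof}
Fix an integer $a\geq3h_\phi/\eps$, keep the notation of Lemma~\ref{block}, and take $K'=K(\La)$. Write $d=su$, where $s$ is the separable degree, and put $L'=L(\alpha^u)$. Then $L'/L$ is separable of degree $s$, and $x\mapsto x^u$ is an isomorphism of $L(\alpha)$ onto $L'$. If $\mathfrak d_v$ is the exponent at $v$ of the discriminant of $L'/L$, the Hurwitz formula gives
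\begin{equation}\label{hurwitz}
\gamma(L(\alpha))=\frac{\gamma(L')}{u}=\frac{\gamma(L)}{u}+\frac1{su}\sum_vw_v\mathfrak d_v.
\end{equation}

Fix $v$, and let $e\geq0$ be minimal with $b^e\geq s$, so that $b^e\leq bs$. For $0\leq j<s$ with base $b$ expansion $j=\sum_{l<e}j_lb^l$, set
\[
G_j(x):=\prod_{l<e}B_{j_l}(\phi_{T^{al}}(x)),\qquad \rho_j^*:=ec_v+\sum_{l<e}\rho_{j_l}.
\]
Then $G_j\in L[x]$ is monic of degree $j$, and Lemmas~\ref{block} and~\ref{heights}(i) give
\begin{equation}\label{Gj}
\ell_v(G_j(x))\leq\rho_j^*+(b+\dots+b^e)\hh_v(x)\leq\rho_j^*+2bs\,\hh_v(x).
\end{equation}
The digit $j_l$ is periodic in $j$ with period $b^{l+1}$. On a full period the mean of $\rho_{j_l}$ is at most $\kappa_v/2$, and an incomplete period contributes at most $b^{l+2}c_v$. Therefore
\begin{equation}\label{rhosum}
\sum_{j<s}\rho_j^*\leq s\Bigl(ec_v+\frac{e\kappa_v}{2}+2b^2c_v\Bigr).
\end{equation}

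Choose $\pi_j\in L^\times$ with $\rho_j^*\leq\ell_v(\pi_j)\leq\rho_j^*+c_v$. This is possible because $c_v\in\ell_v(L^\times)$, and $\rho_j^*=0$ when $c_v=0$. Put $x_j:=(G_j(\alpha)/\pi_j)^u\in L'$. By weak approximation there is a nonzero $y\in L'$ with $\ell_v(\iota y)=\max_j\ell_v(\iota x_j)$ for every $L$-embedding $\iota$ of $L(\alpha)$ in $\overline{L}_v$. By \eqref{Gj}, $\ell_v(\iota y)\leq2ubs\,\hh_v(\iota\alpha)$. The elements $x_j/y$ are integral at all places above $v$, so their discriminant has order at least $\mathfrak d_v$. Since the $G_j$ are monic, this discriminant equals
\[
\Delta\cdot\prod_j\pi_j^{-2u}\cdot\prod_\iota(\iota y)^{-2},
\]
where $\Delta\in L^\times$ is the discriminant of the minimal polynomial of $\alpha^u$. Hence
\[
\ell_v(\Delta)+w_v\mathfrak d_v\leq2u\sum_{j<s}(\rho_j^*+c_v)+4ubs\sum_\iota\hh_v(\iota\alpha).
\]
Now sum over $v$. By \eqref{product}, \eqref{rhosum} and Lemma~\ref{heights}(ii),
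\[
\frac1{su}\sum_vw_v\mathfrak d_v\leq e(a+3h_\phi)+(4b^2+2)h_\phi+4bs\,\hh(\alpha).
\]
As $e\leq1+(\log_qd)/(ra)$, the theorem follows from \eqref{hurwitz}.
\end{proof}

\section{The generating series of an orbit}
Let $t$ be a new variable and let $\cF:=\Kb((1/t))$, equipped with the degree in $t$. The degree of a vector or a polynomial with coefficients in $\cF$ means the largest degree in $t$ of these coefficients. For $g\in\cF$ and $i\in\mathbb Z$, the twist $g^{(i)}$ is obtained by raising the coefficients of $g$ to the power $q^i$; matrices are twisted entrywise. For $\alpha\in\Kb$ set
\[
f_\alpha:=\sum_{i\geq0}\phi_{T^i}(\alpha)\,t^{-i-1},\qquad
\bff_\alpha:=\bigl(f_\alpha,f_\alpha^{(1)},\dots,f_\alpha^{(r-1)}\bigr)^{\mathrm{tr}},
\]
and let
\[
\Phi:=\begin{pmatrix}
0&1&\cdots&0\\
\vdots&&\ddots&\vdots\\
0&0&\cdots&1\\
t-T&-A_1&\cdots&-A_{r-1}
\end{pmatrix},
\]
with $\Phi=t-T$ when $r=1$. The relation $\phi_{T^{i+1}}=\phi_T\circ\phi_{T^i}$ says that
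\begin{equation}\label{diffeq}
\Phi\,\bff_\alpha=\bff_\alpha^{(1)}+(0,\dots,0,\alpha)^{\mathrm{tr}}.
\end{equation}

\begin{lemma}\label{series}
\begin{enumerate}
\item If $\bg\in\cF^r$ and $\Phi\bg-\bg^{(1)}\in\Kb[t]^r$, then $\bg\equiv\bff_\beta$ modulo $\Kb[t]^r$, where $\beta$ is the coefficient of $t^{-1}$ in the first entry of $\bg$.
\item If $\bff_\alpha\in\Kb(t)^r$, then $\alpha$ is a torsion point.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), work modulo polynomials. The first $r-1$ rows show that the entries of $\bg$ are the successive twists of the first entry $\sum_{i\geq0}\beta_it^{-i-1}$. The last row then gives $\beta_{i+1}=\phi_T(\beta_i)$.

For (ii), let $a(t)$ be the monic least common denominator of $\bff_\alpha$. That of $\bff_\alpha^{(1)}$ is $a^{(1)}$, which divides $a$ by \eqref{diffeq}. So $a\in\F_q[t]$. The coefficient of $t^{-1}$ in the polynomial $af_\alpha$ is $\phi_{a(T)}(\alpha)$, which must vanish.
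\end{proof}

Let $X=(X_0,\dots,X_{r-1})$ be a row of variables. Let $S_N$ be the space of homogeneous forms of degree $N$ in $X$ over $\Kb(t)$. For a $\Kb(t)$-vector space $W$ write $\widehat W:=W\otimes_{\Kb(t)}\cF$. Let $\sigma$ be the ring automorphism of $\cF[X]$ defined by
\[
\sigma g=g^{(-1)}\quad(g\in\cF),\qquad \sigma(X\cdot\bg)=X\cdot(\Phi\bg)^{(-1)}\quad(\bg\in\cF^r).
\]
It maps $S_N$ onto itself and $\Kb[t][X]$ into itself. Being bijective and semilinear, it maps every $\sigma$-stable subspace of $S_N$ onto itself. By \eqref{diffeq}, the linear form $F_\alpha:=X\cdot\bff_\alpha$ satisfies
\begin{equation}\label{sigmaF}
\sigma F_\alpha=F_\alpha+\alpha^{1/q}X_{r-1}.
\end{equation}
The next lemma expresses the purity and simplicity of the $t$-motive of $\phi$, and the one after it rests on Anderson's description of its endomorphisms~\cite{Anderson}. We give direct proofs.

\begin{lemma}\label{pure}
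\begin{enumerate}
\item For $G\in\hS_N$ we have $\deg\sigma G\leq\deg G+N$ and $\deg\sigma^rG=\deg G+N$.
\item The only $\sigma$-stable subspaces of $S_1$ are $0$ and $S_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality holds because $\deg\Phi=1$. Next, $\sigma^r(X\cdot\bg)=X\cdot(\Phi_r\bg)^{(-r)}$ with $\Phi_r=\Phi^{(r-1)}\cdots\Phi^{(1)}\Phi$. If $\bg$ has entries $g_0,\dots,g_{r-1}$, then $\Phi_r\bg$ has entries $g_r,\dots,g_{2r-1}$, where
\[
g_{r+i}=(t-T^{q^i})g_i-\sum_{l=1}^{r-1}A_l^{q^i}g_{i+l}.
\]
By induction on $i$, $\Phi_r=tU+U'$ with $U$ and $U'$ constant and $U$ unitriangular. So $t^{-1}\Phi_r\in\GL_r(\Kb[[1/t]])$. Thus $\sigma^r$ raises degrees by exactly $N$ on the $N$-th symmetric power of $\hS_1$, which is (i), and likewise on the $N$-th exterior power.

If a stable subspace of $S_1$ has dimension $e>0$, let $w$ span its top exterior power. Then $\sigma w=gw$ with $g\in\Kb(t)^\times$, so $e=\deg\sigma^rw-\deg w=r\deg g$. Hence $e=r$.
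\end{proof}

\begin{lemma}\label{independent}
Let $\alpha_1,\dots,\alpha_n$ be independent. If $H\subset S_1^n$ is a $\sigma$-stable subspace such that $(F_{\alpha_1},\dots,F_{\alpha_n})\in S_1^n+\widehat H$, then $H=S_1^n$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma~\ref{pure}(ii), $S_1^n/H$ with its action of $\sigma$ is a direct sum of copies of $S_1$. So there is a nonzero linear map $S_1^n\to S_1$ that commutes with $\sigma$ and vanishes on $H$. It is given by $r\times r$ matrices $B_1,\dots,B_n$ over $\Kb(t)$, not all zero, with
\begin{equation}\label{Bk}
B_k^{(1)}\Phi=\Phi B_k,\qquad \sum_kB_k\bff_{\alpha_k}\in\Kb(t)^r.
\end{equation}
Each $B_k$ is zero or invertible, again by Lemma~\ref{pure}(ii).

Let $Z$ be the set of poles of $B_k$ in $\Kb\setminus\overline{\F}_q$. Since $\det\Phi=\pm(t-T)$, the sets $Z$ and $\{\zeta^q:\zeta\in Z\}$ agree away from $T$. If $Z$ were nonempty, it would contain a maximal string $\zeta,\zeta^q,\dots,\zeta^{q^l}$, and we would get $\zeta=T=\zeta^{q^{l+1}}$, which is absurd. So after multiplying by a nonzero element of $\F_q[t]$ we may assume that all $B_k$ have polynomial entries.

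By \eqref{diffeq}, \eqref{Bk} and Lemma~\ref{series}(i), for every $x\in\Kb$ we have $B_k\bff_x\equiv\bff_{u_k(x)}$ modulo $\Kb[t]^r$, where $u_k\in\Kb\{\tau\}$ does not depend on $x$. Since $t\,\bff_x\equiv\bff_{\phi_T(x)}$, we have $u_k\in\End(\phi)$. If $B_k\neq0$ then $u_k\neq0$, for otherwise $\bff_{\alpha_k}$ would be rational and $\alpha_k$ would be torsion. Finally $\sum_ku_k(\alpha_k)$ is torsion by \eqref{Bk} and Lemma~\ref{series}(ii). This contradicts independence.
\end{proof}

\section{Graded Pad\'e approximation}
In this section $\alpha_1,\dots,\alpha_n$ are independent points and $F_k:=F_{\alpha_k}$. Fix $N\geq1$ and put
\[
E:=S_N\times S_{N-1}^n,\qquad m:=\dim E,\qquad \nu:=\frac{N+r-1}{N}.
\]
Let $E_0\subset E$ be the free $\Kb[t]$-module of tuples with polynomial coefficients. To a tuple $P=(P_0,P_1,\dots,P_n)\in E$ we attach the \emph{remainder}
\[
R(P):=P_0+P_1F_1+\dots+P_nF_n\in\hS_N.
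\]
We let $\sigma$ act on $E$ by
\[
\sigma P:=\Bigl(\sigma P_0+X_{r-1}\sum_{k=1}^n\alpha_k^{1/q}\,\sigma P_k,\ \sigma P_1,\dots,\sigma P_n\Bigr).
\]
This map is bijective and semilinear, it sends $E_0$ into itself, and $R(\sigma P)=\sigma R(P)$ by \eqref{sigmaF}. We begin with a weak form of Macaulay's bound for Hilbert functions.

\begin{lemma}\label{macaulay}
If $V_0\subset S_{N-1}$ and $W\subset S_N$ are subspaces with $S_1V_0\subset W$, then $\codim W\leq\nu\codim V_0$.
\end{lemma}

\begin{proof}
Fix a monomial order. Let $I$ be the set of exponents of degree $N-1$ that are not leading exponents of elements of $V_0$, and define $I'$ in the same way for $W$. Then $|I|=\codim V_0$ and $|I'|=\codim W$. Lowering a positive entry of an element of $I'$ by one gives an element of $I$. Hence
\[
N|I'|=\sum_{i=0}^{r-1}\sum_{a\in I'}a_i\leq\sum_{i=0}^{r-1}\sum_{a\in I}(a_i+1)=(N-1+r)|I|.\qedhere
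\]
\end{proof}

\begin{lemma}\label{stable}
Let $U\subset E$ be a $\sigma$-stable subspace. Let $V$ be its projection to $S_{N-1}^n$, and let $W:=\{P_0\in S_N:(P_0,0,\dots,0)\in U\}$. Then
\[
n\codim W\leq\nu\codim V.
\]
\end{lemma}

\begin{proof}
Both $V$ and $W$ are $\sigma$-stable. We first show that
\begin{equation}\label{RinW}
R(P)\in\widehat W\qquad\text{for all }P\in U.
\end{equation}
For $G\in\hS_N$ put $\deg_WG:=\inf\{\deg(G-G'):G'\in\widehat W\}$. This is $-\infty$ only if $G\in\widehat W$, and $\deg_W\sigma^rG=\deg_WG+N$ by Lemma~\ref{pure}(i). For $P\in U$, the form $P_0$ is congruent modulo $W$ to a fixed linear function of $(P_1,\dots,P_n)$. So there is a constant $C_U$ with
\[
\deg_WR(P)\leq\max_{k\geq1}\deg P_k+C_U\qquad(P\in U).
\]
If we replace $P$ by $\sigma^{ri}P$, the left side increases by $iN$ and the right side by $i(N-1)$. Letting $i\to\infty$ proves \eqref{RinW}.

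Now \eqref{RinW} says that $(F_1,\dots,F_n)$ solves an inhomogeneous system of linear equations with coefficients in $\Kb(t)$. It therefore lies in $S_1^n+\widehat H$, where
\[
H:=\Bigl\{(G_1,\dots,G_n)\in S_1^n:\ \sum_kP_kG_k\in W\text{ for all }(P_1,\dots,P_n)\in V\Bigr\}
\]
is the solution space of the homogeneous system. Since $\sigma V=V$ and $\sigma W=W$, the space $H$ is $\sigma$-stable, and $H=S_1^n$ by Lemma~\ref{independent}. Thus $V\subset V_0^n$, where $V_0:=\{G\in S_{N-1}:S_1G\subset W\}$. So $\codim V\geq n\codim V_0$, and Lemma~\ref{macaulay} completes the proof.
\end{proof}

\begin{theorem}\label{pade}
Let $M\geq0$ and $D$ be integers with
\[
D\leq\frac{nM}{n+\nu}-mN.
\]
Then $E_0$ has a $\Kb[t]$-basis consisting of tuples $P$ such that
\begin{equation}\label{padecond}
\deg P_k\leq M-D\quad(1\leq k\leq n),\qquad \deg R(P)\leq-D.
\end{equation}
\end{theorem}

\begin{proof}
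Put $J(P):=(R(P),t^{-M}P_1,\dots,t^{-M}P_n)$, viewed in $\cF^m$ through the monomial basis, and let $\delta(P):=\deg J(P)$. Condition \eqref{padecond} reads $\delta(P)\leq-D$. The map $J$ is block triangular, so for any basis $\be_1,\dots,\be_m$ of $E_0$ the determinant of the vectors $J(\be_i)$ has degree $-Mn\dim S_{N-1}$. This bounds $\sum_i\delta(\be_i)$ from below. Choose a basis for which the sum is minimal (a reduced basis in the sense of Mahler~\cite{Mahler}), ordered so that the numbers $\delta_i:=\delta(\be_i)$ are non-decreasing. The leading coefficient vectors of the $J(\be_i)$ are linearly independent over $\Kb$, since a relation among them would allow us to lower one $\delta_i$. Consequently
\begin{equation}\label{reduced}
\sum_{i=1}^m\delta_i=-Mn\dim S_{N-1},\qquad
\delta\Bigl(\sum_ig_i\be_i\Bigr)=\max_i(\deg g_i+\delta_i)\quad(g_i\in\Kb[t]).
\end{equation}

Let $s<m$ be the largest index with $\delta_{s+1}>\delta_s+N$, and let $s=0$ if there is none. Then $\delta_m\leq\delta_{s+1}+mN$. By Lemma~\ref{pure}(i), for $i\leq s$ the element $\sigma\be_i$ of $E_0$ has $\delta(\sigma\be_i)\leq\delta_i+N<\delta_{s+1}$. By \eqref{reduced} it is a combination of $\be_1,\dots,\be_s$. So the $\Kb(t)$-span $U$ of $\be_1,\dots,\be_s$ is $\sigma$-stable. Let $V$ and $W$ be as in Lemma~\ref{stable}.

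The module $\bigoplus_{i\leq s}\Kb[t]\be_i$ has free image in $S_{N-1}^n$. It therefore has a basis consisting of $\dim W$ tuples of the form $(P_0,0,\dots,0)$ and $\dim V$ tuples with linearly independent projections to $V$. The images of these tuples under $J$ have a block triangular $s\times s$ minor equal to $t^{-M\dim V}$ times a nonzero polynomial. The corresponding minor of $J(\be_1),\dots,J(\be_s)$ differs from it by a nonzero constant, so $\sum_{i\leq s}\delta_i\geq-M\dim V$. With \eqref{reduced} this gives
\[
(m-s)\,\delta_{s+1}\leq\sum_{i>s}\delta_i\leq-M\codim V.
\]
By Lemma~\ref{stable}, $0<m-s=\codim V+\codim W\leq(1+\nu/n)\codim V$. Hence $\delta_{s+1}\leq-nM/(n+\nu)$, and $\delta_m\leq-D$.
\end{proof}

\begin{example}
Take the Carlitz module $\phi_T=T+\tau$ and $n=N=1$. Then \eqref{padecond} describes ordinary Pad\'e approximants to $f_\alpha$ near the diagonal. Column operations give
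\[
\det\bigl(\phi_{T^{i+j}}(\alpha)\bigr)_{0\leq i,j<l}=\det\bigl(\phi_{T^i}(\alpha)^{q^j}\bigr)_{0\leq i,j<l}.
\]
The right side is a Moore determinant, which is nonzero if $\alpha$ is not torsion. So these Hankel determinants of $f_\alpha$ never vanish. Theorem~\ref{pade} replaces this identity in higher rank.
\end{example}

\section{A lower bound for the genus}
Since $T,A_1,\dots,A_{r-1}$ generate $K$ over $\F_q$, one of them is not a $p$-th power in $K$. Call it $z$. Then $K$ is separable over $\F_q(z)$, and we write $x'=dx/dz$ for $x\in K$. The operator
\[
\mu:=T'+A_1'\tau+\dots+A_{r-1}'\tau^{r-1}\in K\{\tau\}
\]
is nonzero, and every derivation $\partial$ of $L$ satisfies
\begin{equation}\label{derivative}
\partial(\phi_T(x))=T\,\partial x+\mu(x)\,\partial z\qquad(x\in L).
\end{equation}
We will use a large Frobenius power of this identity. That multiplies the main terms of our estimate by $q^j$ and leaves the height of the Pad\'e approximants unchanged. The next lemma restores the shape of \eqref{derivative} after such a power is taken.

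\begin{lemma}\label{twist}
For each $j\geq0$ there are $u_j,\mu_j\in K\{\tau\}$ with $\mu_j\neq0$, $\deg_\tau\mu_j<r$, and
\[
\tau^j\mu=\mu_j+T^{q^j}u_j-u_j\phi_T.
\]
\end{lemma}

\begin{proof}
The $K$-linear map $u\mapsto u\phi_T-T^{q^j}u$ raises the degree by $r$ and preserves the leading coefficient. So $u_j$ and $\mu_j$ exist by division with remainder. Suppose that $\mu_j=0$. Then $u_j\neq0$; let $a\tau^i$ be its lowest term. The coefficient of $\tau^i$ on the right side is $(T^{q^j}-T^{q^i})a$, which forces $i\geq j$. The right side then has degree at least $j+r$, while $\deg_\tau\tau^j\mu<j+r$.
\end{proof}

\begin{theorem}\label{lower}
For every $n\geq1$ and $\eps>0$ there is a constant $C=C(\phi,n,\eps)$ with the following property. Let $\alpha_1,\dots,\alpha_n$ be independent, let $L$ be a finite separable extension of $K(\alpha_1,\dots,\alpha_n)$, and let $M\geq0$ be an integer such that $\hh(\alpha_k)\leq q^{-rM}$ for all $k$. Then
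\[
\gamma(L)\geq\Bigl(\frac{n}{n+1}-\eps\Bigr)M-C.
\]
\end{theorem}

\begin{proof}
Put $C_1:=nq^{r-1}(1+h_\phi)$. Choose $N$, and then $Q=q^j$, so large that
\begin{equation}\label{choices}
\frac{n}{n+\nu}\geq\frac{n}{n+1}-\frac\eps2,\qquad \frac{C_1\dim S_N}{Q}\leq\frac\eps2.
\end{equation}
These choices, like the constants $C_2$ and $C_3$ below, depend only on $\phi$, $n$ and $\eps$. Let $D:=\lfloor nM/(n+\nu)\rfloor-mN$. We may assume that $D\geq1$, since otherwise $M$ is bounded and we can use $\gamma(L)\geq-2$. Write
\[
\alpha_{k,i}:=\phi_{T^i}(\alpha_k),\qquad \beta_v:=q^{r-1}\max_{k}\max_{0\leq i\leq M}\ell_v^+(\alpha_{k,i}).
\]
By Lemma~\ref{heights}(iii), $\sum_v\beta_v\leq C_1$.

\textbf{Step 1: differentiating the orbits.} Fix a nonzero differential $\omega$ of $L$ and put $\partial x:=dx/\omega$. Set
\[
\vartheta:=T^Q,\qquad Z:=(\partial z)^Q,\qquad Y_{k,i}:=(\partial\alpha_{k,i})^Q+Z\,u_j(\alpha_{k,i}).
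\]
The field $L$ is separable over $\F_q(z,\alpha_1,\dots,\alpha_n)$, so $\partial z,\partial\alpha_1,\dots,\partial\alpha_n$ are not all zero. Hence $Z,Y_{1,0},\dots,Y_{n,0}$ are not all zero. By \eqref{derivative} and Lemma~\ref{twist},
\[
Y_{k,i+1}=\vartheta\,Y_{k,i}+Z\,\mu_j(\alpha_{k,i}).
\]
Let $\xi\in K^r\setminus\{0\}$ be the vector of coefficients of $\mu_j$, and let $F_k^*(t,X)$ be the sum of the terms of $F_k$ in $t^{-1},\dots,t^{-M}$. Then $F_k^*(\vartheta,\xi)=\sum_{i<M}\mu_j(\alpha_{k,i})\vartheta^{-i-1}$, and the recursion gives
\begin{equation}\label{approx}
Y_{k,0}+Z\,F_k^*(\vartheta,\xi)=\vartheta^{-M}\,Y_{k,M}.
\end{equation}

For $x\in L$ we have $\ord_v(dx)\geq2\min(\ord_vx,0)$, that is, $\ell_v(\partial x)\leq w_v\ord_v(\omega)+2\ell_v^+(x)$. Therefore
\begin{equation}\label{Ysize}
\ell_v(Z),\ \ell_v(Y_{k,i})\ \leq\ Q\,w_v\ord_v(\omega)+\eta_v\qquad(0\leq i\leq M),
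\end{equation}
where $\eta_v:=2Q(\ell_v^+(z)+\beta_v)+\max_k\max_{i\leq M}\ell_v^+(u_j(\alpha_{k,i}))$. As $u_j$ is a fixed polynomial, $\sum_v\eta_v\leq C_2$.

\textbf{Step 2: a nonzero linear form.} For $P\in E_0$ define
\begin{equation}\label{Theta1}
\Theta(P):=\sum_{k=1}^nP_k(\vartheta,\xi)\,Y_{k,0}-P_0(\vartheta,\xi)\,Z.
\end{equation}
This map is $\Kb[t]$-linear if $t$ acts on $\Kb$ as $\vartheta$. It is not identically zero, because $\xi\neq0$ and $(Z,Y_{1,0},\dots,Y_{n,0})\neq0$. By Theorem~\ref{pade}, it does not vanish identically on the $\Kb$-space of solutions of \eqref{padecond} in $E_0$.

In such a solution, $-P_0$ is the polynomial part of $\sum_kP_kF_k$. The only condition on the forms $P_1,\dots,P_n$ of degree at most $M-D$ in $t$ is that the coefficients of $t^{-1},\dots,t^{1-D}$ in $\sum_kP_kF_k$ vanish. This is a system of at most $M\dim S_N$ linear equations, and each entry of its matrix is $0$ or some $\alpha_{k,i}^{q^l}$ with $i<M$ and $l<r$. By Cramer's rule, the solution space has a basis whose coordinates are zero or, up to sign, minors of this matrix (the empty minor being $1$). Choose $P$ in this basis with $\Theta(P)\neq0$. Its coefficients lie in $L$.

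Put $G:=P_0+\sum_kP_kF_k^*$, a Laurent polynomial in $t$. Since $\deg(F_k-F_k^*)<-M$, we have $\deg G\leq-D$. Every coefficient $x\in L$ of $P_0,\dots,P_n$ and $G$ satisfies
\begin{equation}\label{Psize}
\ell_v(x)\leq(M\dim S_N+1)\,\beta_v.
\end{equation}
Substituting \eqref{approx} in \eqref{Theta1} gives a second expression,
\begin{equation}\label{Theta2}
\Theta(P)=\sum_{k=1}^n\vartheta^{-M}P_k(\vartheta,\xi)\,Y_{k,M}-G(\vartheta,\xi)\,Z.
\end{equation}

\textbf{Step 3: the product formula.} Only non-negative powers of $\vartheta$ occur in \eqref{Theta1}, and only powers with exponent at most $-D$ occur in \eqref{Theta2}. We use \eqref{Theta1} when $\ell_v(T)\leq0$ and \eqref{Theta2} when $\ell_v(T)>0$. In both cases \eqref{Ysize} and \eqref{Psize} give
\[
\ell_v(\Theta(P))\leq Q\,w_v\ord_v(\omega)-QD\,\ell_v^+(T)+(M\dim S_N+1)\beta_v+\eta_v+N\max_i\ell_v^+(\xi_i).
\]
Since $\Theta(P)\in L^\times$, summing over $v$ and using \eqref{product} and \eqref{gamma} yields
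\[
0\leq Q\,\gamma(L)-QD+MC_1\dim S_N+C_3.
\]
Dividing by $Q$, we obtain the theorem from \eqref{choices} and the definition of $D$.
\end{proof}

\section{Lower bounds for the canonical height}
We now drop the assumption $A_r=1$.

\begin{theorem}\label{main}
Let $\phi$ be a Drinfeld module of any rank as in \eqref{phi}. For every $n\geq1$ and $\eps>0$ there is a constant $c=c(\phi,n,\eps)>0$ such that, whenever $\alpha_1,\dots,\alpha_n\in\Kb$ are linearly independent over $\End(\phi)$,
\[
\max_{1\leq k\leq n}\hh(\alpha_k)\geq c\,[K(\alpha_1,\dots,\alpha_n):K]^{-1-\frac1n-\eps}.
\]
\end{theorem}

\begin{proof}
If $\la^{q^r-1}=A_r$, then $\la\phi_T\la^{-1}$ is monic. Passing to this module, to the field generated over $\K$ by its coefficients, and to the points $\la\alpha_k$ preserves canonical heights and independence, and it changes the degree by a bounded factor. So we may assume that $A_r=1$.

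Let $d=[K(\alpha_1,\dots,\alpha_n):K]$ and $\eta=\max_k\hh(\alpha_k)$. We may assume that $\eta\leq1/d$. Fix $0<\eps'<1/2$ and let $K'$ be the field given by Theorem~\ref{upper} for $\eps'$. Put $L_0=K'$ and $L_k=L_{k-1}(\alpha_k)$. The degrees $[L_k:L_{k-1}]$ have product at most $d$, so $n$ applications of Theorem~\ref{upper} give
\[
\gamma(L_n)\leq\Bigl(\frac1r+\eps'\Bigr)\log_qd+C,
\]
with $C$ depending only on $\phi$, $n$ and $\eps'$. The field $L_n$ is separable over $K(\alpha_1,\dots,\alpha_n)$. By Theorem~\ref{lower}, after enlarging $C$, every integer $M\geq0$ with $\eta\leq q^{-rM}$ satisfies
\[
\Bigl(\frac{n}{n+1}-\eps'\Bigr)rM\leq(1+r\eps')\log_qd+C.
\]
So there is a largest such $M$, and for it $\eta>q^{-r(M+1)}$. The theorem follows on taking $\eps'$ small enough.
\end{proof}

\begin{corollary}\label{lehmer}
For every Drinfeld module $\phi$ as in \eqref{phi} and every $\eps>0$ there is a constant $c>0$ such that all non-torsion points $\alpha\in\Kb$ satisfy
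\[
\hh(\alpha)\geq c\,[K(\alpha):K]^{-2-\eps}.
\]
\end{corollary}

\begin{proof}
Take $n=1$ in Theorem~\ref{main}.
\end{proof}

\begin{corollary}\label{rank}
For every $\eps>0$ there is a constant $c=c(\phi,\eps)>0$ such that an extension of $K$ of degree $d$ contains at most $1/\eps$ independent points of canonical height less than $c\,d^{-1-\eps}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with $n=\lfloor1/\eps\rfloor+1$ and with $\eps-1/n$ in place of $\eps$.
\end{proof}

\begin{remark}
Corollary~\ref{lehmer} also covers Drinfeld modules of generic characteristic over a global function field whose coefficient ring is more general than $\F_q[T]$. Indeed, restricting the action to $\F_q[T]$, for a nonconstant element $T$ of that ring, changes neither the torsion points nor, up to normalization, the canonical height.
\end{remark}

\begin{remark}
With $N=1$ the argument would give the exponent $1+r/n+\eps$. It is the use of forms of large degree, for which $\nu$ is close to $1$, that removes the rank. The exponent in Corollary~\ref{lehmer} cannot be less than $1$: if $\beta\in K$ is not torsion and $\phi_{T^M}(\alpha)=\beta$, then $\hh(\alpha)=q^{-rM}\hh(\beta)$ and $[K(\alpha):K]\leq q^{rM}$. The exponent $1+\eps$ would follow if Theorem~\ref{lower} held for $n=1$ with $1$ in place of $1/2$. We do not know whether it does.
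\end{remark}

\end{document}
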